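\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}{Remark}

\newcommand{\bA}{\mathsf{A}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tft}{\widetilde{\mathfrak{t}}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\vk}{\varkappa}
\newcommand{\Wh}{\widehat{W}}
\newcommand{\Wt}{\widetilde{W}}
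\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\stab}{\mathrm{Stab}}
\newcommand{\Attr}{\mathrm{Attr}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\extpow}{{\textstyle\bigwedge}^{\bullet}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ch}{ch}

\title{Index vertices and stable envelopes of Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the index vertex of a Higgs branch equals, up to an explicit power of $\hbar$, the Euler characteristic of a $K$-theoretic stable envelope of the resolved Coulomb branch. Dinkins and Smirnov proved this for the cotangent bundle of the full flag variety and big enough slopes, and predicted it for general 3d mirror pairs. Our theorem covers all generic slopes and all quiver gauge theories whose two branches are smooth and symplectic with finitely many fixed points. It also applies to other gauge groups, and it extends to non-generic slopes. With no assumption on the Coulomb branch or on the fixed points, we show that the index vertex is a rational function with an explicit denominator.
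\end{abstract}

\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group, $\bA^!$ a torus, and $N$ a representation of $G\times\bA^!$. These data give a pair of 3d mirror varieties:
\begin{itemize}
\item The Higgs branch $X^!$ is the symplectic reduction of $T^*N$ by $G$. It depends on a character $\theta$ of $G$.
\item The resolved Coulomb branch $X$ is defined in \cite{BFN,BFNline}. It depends on a cocharacter $\vk$ of $\bA^!$.
\end{itemize}
The main example comes from a quiver, in which case $X^!$ is a Nakajima variety.

For a fixed point $p\in X^!$ and a slope $s\in\mathrm{Lie}_\RR(\bA^!)$, the index vertex $\Ind^s_p$ is a limit of the $K$-theoretic count of quasimaps to $X^!$. It is a power series in the K\"ahler parameters of $X^!$, which are the equivariant parameters of $X$. When $X^!$ is the cotangent bundle of the full flag variety, Dinkins and Smirnov \cite[Theorems 2 and 3]{DS} identified this series with the Euler characteristic of a stable envelope of $X$. They require $s$ to be generic and \emph{big enough}, meaning that $s_i>0$ and $s_i+\dots+s_j>j-i-1$. They predicted the same relation for all smooth mirror pairs with finitely many fixed points, and pointed to Coulomb branches as a source of such pairs.

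In this paper we prove this prediction for Higgs and Coulomb branches. Theorem \ref{main} gives a bijection $p\mapsto r(p)$ of fixed points such that
\[
\chi\big(X,\stab^s(r(p))\big)=\hbar^{k_p(s)}\,\Ind^s_p
\]
for generic $s$. Here $X$ is the resolution on which $s$ is ample, and $k_p(s)\ge0$ is an explicit integer. It vanishes for full flag varieties and for large slopes, but not in general.

For a quiver, the only hypothesis is that both varieties are smooth and symplectic with finitely many fixed points. This includes all quiver varieties of finite and affine type $A$, among them the Hilbert scheme of points in the plane, and those of type $ADE$ with minuscule framing. For other groups we need the additional conditions listed in section \ref{assumptions}. We do not treat mirror pairs that do not arise from a pair $(G,N)$.

Theorem \ref{walls} gives the formula for non-generic slopes, generalizing \cite[Theorem 4]{DS}. Theorem \ref{rational} shows that the index vertex is rational for every slope, even when the fixed points are not isolated and $X$ is singular. In particular, it applies to the Nakajima varieties of an arbitrary quiver.

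The paper is organized as follows. Section \ref{branches} fixes the notation. In section \ref{index} we write the index vertex as a sum over a lattice, and prove a quadratic identity for its coefficients. In section \ref{bundles} we study vector bundles on $X$ whose Euler pairings are similar lattice sums. In section \ref{envelopes} we build the stable envelopes from these bundles. Section \ref{theorems} contains the main theorems, and the last section works out an example with $k_p(s)\neq0$.

We end with some remarks on earlier work. The proof in \cite{DS} takes a limit of the mirror symmetry of vertex functions \cite{Din}, using \cite{KS}. That symmetry is also available for hypertoric varieties \cite{SZ} and for bow varieties of finite type $A$ \cite{BD}, which are the closest earlier results. Our proof uses neither this symmetry nor elliptic stable envelopes. The vector bundles and the algebras acting on them are due to Webster \cite{W1,W2}; we derive the properties we need from Teleman's description of Coulomb branches \cite{Tel}. The idea that stable envelopes are classes of standard modules is due to Bezrukavnikov and Okounkov, and is developed in \cite{SZZ,Hik}. The relation between quasimaps and Verma modules of Coulomb branches appears in \cite{BDGHK,HKW,BT}.

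\section{Higgs and Coulomb branches}\label{branches}

\subsection{The Higgs branch}
Let $T\subset G$ be a maximal torus of rank $l$, with cocharacter lattice $\Lambda$ and Weyl group $W$. Let $\ft\subset\tft$ be the real Lie algebras of $T\subset T\times\bA^!$. For $\xi\in\tft$, we write $\bar\xi$ for the image of its $\ft$-component in $\pi_1(G)\otimes\RR$. A superscript such as $\xi>0$ selects the weight spaces that are positive on $\xi$.

Let $\mu$ be the moment map on $M=N\oplus N^*$. A point of $M$ is semistable if $\theta(\beta)\geq0$ for every cocharacter $\beta$ of $G$ such that the point lies in $M^{\beta\ge0}$. We always assume:
\begin{itemize}
\item[(A1)] The group $\pi_1(G)$ is torsion free, and $G$ acts freely on $\mu^{-1}(0)^{ss}\neq\emptyset$.
\end{itemize}
Then $X^!=\mu^{-1}(0)^{ss}/G$ is smooth. The points of $\mu^{-1}(0)^{ss}$ are stable, so for them the inequality is strict when $\beta\ne0$.

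Let $\bT^!=\bA^!\times\CC^\times$, where the second factor scales $M$ by $(\hbar^!)^{-1/2}$. A representative $\tilde p\in M$ of a fixed point $p$ determines a homomorphism $\phi_p:\bT^!\to G\times\bA^!$, lifting the projection to $\bA^!$, such that $(\hbar^!)^{-1/2}\phi_p$ fixes $\tilde p$. We choose $\tilde p$ so that $\phi_p$ lands in $T\times\bA^!$. Restricting along $\phi_p$, we have
\begin{equation}\label{tangent}
T_pX^!=(\hbar^!)^{-1/2}M-\mathfrak g-(\hbar^!)^{-1}\mathfrak g .
\end{equation}

\subsection{Hyperplanes}
Let $E$ be the list consisting of the positive roots $\alpha$ and of the weights $\rho$ of $N$ that are nontrivial on $T$, taken with multiplicity. Put $\delta_\alpha=-2$ and $\delta_\rho=1$. The hyperplanes
\begin{equation}\label{arr}
\{\alpha=j\},\quad j\in\ZZ,\qquad\qquad \{\rho=j\},\quad j\in\tfrac12+\ZZ
\end{equation}
cut $\tft$ into alcoves, which are permuted by $\Wh=W\ltimes\Lambda$. Let $\delta(\xi,\xi')$ be the sum of $\delta_e$ over the pairs $(e,j)$ in \eqref{arr} with $j$ strictly between $e(\xi)$ and $e(\xi')$. Set
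\[
\Delta(\xi)=\tfrac12\sum_{e\in E}\delta_e|e(\xi)|,\qquad h(\xi)=\delta(\xi,0)-\#\{\alpha>0\mid\alpha(\xi)\ne0\}.
\]
In terms of $\sn(a)=\#\{j\in\ZZ_{\ge1}\mid a+j<0\}$, a direct count gives
\begin{equation}\label{hn}
h(\xi)=\sum_{\rho\in E,\ \pm}\sn\big(\pm\rho(\xi)-\tfrac12\big)-\sum_{\alpha\in E,\ \pm}\Big(\sn\big(\pm\alpha(\xi)\big)+\sn\big(\pm\alpha(\xi)-1\big)\Big).
\end{equation}
By (A1), $E$ spans $\ft^*$. A \emph{ray} is a primitive vector of $\Lambda$ spanning a line of the arrangement $\{e=0\}_{e\in E}$ in $\ft$.

We write $\hbar=v^2$. For a finite Weyl group $W'$ with longest element $w_0$, we put $[W']=v^{-\ell(w_0)}\sum_{u\in W'}v^{2\ell(u)}$.

\subsection{The Coulomb branch}
Let $\widetilde G=G\times\CC^\times$ act on $N$ through a cocharacter $\vk$ of $\bA^!$. Let $Z$ be the Coulomb branch algebra of $(\widetilde G,N)$, graded by $\pi_1(\CC^\times)=\ZZ$. Let $\nu\in Z_0$ be the equivariant parameter of $\CC^\times$. Following \cite[\S3(ix)]{BFN}, put
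\[
X=\mathrm{Proj}\,\big(Z_{\ge0}/\nu\big).
\]
This is a Poisson variety of dimension $2l$, projective over the Coulomb branch of $(G,N)$.

The torus $\bT=\bA\times\CC^\times_v$ acts on $X$. Here $\bA$ has characters $z^d$ for $d\in\pi_1(G)$, and a monopole operator of charge $d\in\Lambda$ has weight $z^d\hbar^{\Delta(d)}$. For $w\in\Wh$ we write $z^w$ for the character given by its translation part. We regard $\theta$ as a cocharacter of $\bA$, and call $\theta(d)$ the \emph{$\theta$-degree} of $z^d$.

\subsection{Assumptions}\label{assumptions}
The comparison of $X$ and $X^!$ uses three more conditions.
\begin{itemize}
\item[(A2)] Every ray $d$ satisfies $\theta(d)\neq0$ or $\Delta(d)>0$.
\item[(A3)] The cocharacter $\vk$ has finitely many fixed points on $X^!$, and their cocharacters $\gamma_p=\phi_p\circ\vk$ are pairwise non-conjugate.
\item[(A4)] The Poisson variety $X$ is smooth and symplectic, and $\theta$ has finitely many fixed points on it.
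\end{itemize}

\begin{Remark}
For a quiver with generic $\theta$, condition (A1) holds whenever $X^!$ is nonempty. The coordinates of a ray lie in $\{0,1\}$ or in $\{0,-1\}$, which gives (A2). The fixed points with a given $\gamma_p$ form a quiver variety, which is connected by \cite{CB}. So (A3) only asks for finiteness. For a general group, (A2) holds in every good or ugly theory, that is, whenever $\Delta>0$ on $\Lambda\setminus0$.

In the examples of the introduction, $X$ is identified in \cite{BFNline} with a bow variety or a resolved slice in the affine Grassmannian. To check that the bracket is nondegenerate, it suffices to know that $X$ is smooth with trivial canonical bundle. Indeed, the top power of the bivector is then a function on the normal affine Coulomb branch, and it is invertible in codimension one by \cite[\S6]{BFN}.
\end{Remark}

\section{Index vertex}\label{index}

\subsection{Vertex function and index limit}
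Let $\mathsf{QM}^d_p$ be the space of stable quasimaps from $\mathbb P^1$ to $X^!$ of degree $d\in\pi_1(G)$ with value $p$ at $\infty$, see \cite{CKM,Ok}. The torus $\CC^\times_q$ acts on the source. The vertex function is
\[
V_p=\sum_d(-1)^{\langle\det N,d\rangle}z^d\,\chi\big(\mathsf{QM}^d_p,\ \cO_{\rm vir}\otimes K_{\rm vir}^{1/2}\big).
\]
We use the reduced virtual tangent space, so the series starts with $1$. In localization formulas a weight $\sw$ contributes $\hat a(\sw)=(\sw^{1/2}-\sw^{-1/2})^{-1}$, and $\hat a$ is extended multiplicatively.

\begin{Definition}
The index vertex $\Ind^s_p$ of slope $s\in\mathrm{Lie}_\RR(\bA^!)$ is the coefficientwise limit of $V_p$ as $q\to0$, after the substitutions $\hbar^!=q/\hbar$ and $a^!\mapsto a^!q^s$. Here $a^!$ denotes the coordinates on $\bA^!$.
\end{Definition}

This is the index vertex of \cite{DS}, written in the variables of $X$. Their K\"ahler parameters are $z_i^!=\hbar z_i$.

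Let $\val\sw$ be the exponent of $q$ in a weight $\sw$ after these substitutions. Define $x_p\in\tft$ by $e(x_p)=\val(e\circ\phi_p)$ for all characters $e$ of $T\times\bA^!$.

\subsection{Local models}\label{local}
For $x\in\tft$, let $L\subset G$ be the centralizer of $e^{2\pi ix}$. It is connected by (A1), and its roots are those with $\alpha(x)\in\ZZ$. We write $W_L$ for its Weyl group. Let $M_L=N_L\oplus N_L^*$ be the sum of the weight spaces of $M$ whose weights take a value in $\frac12+\ZZ$ at $x$. Semistability in $M_L$ is the same for $L$ and for $G$ by \cite{Kempf}. So
\[
Y=\big(\mu^{-1}(0)^{ss}\cap M_L\big)/L
\]
is a smooth closed subvariety of $X^!$. When working with $M_L$, we write $v$ for the scaling weight.

Suppose that no weight of $M_L$ vanishes on $\zeta\in\tft$. Let $L^{\zeta\ge0}$ be the associated parabolic subgroup, and put
\begin{gather*}
T_Y=vM_L-\fl-\hbar\fl,\qquad T_\zeta=vM_L^{\zeta>0}-\fl^{\zeta\ge0}-\hbar\fl^{\zeta>0},\\
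\sg(\zeta)=(-1)^{\dim N_L^{\zeta>0}-\dim\fl^{\zeta\ge0}} .
\end{gather*}
On the stack $[M_L^{\zeta>0}/L^{\zeta\ge0}]$, take the Koszul complex of $\mu:M_L^{\zeta>0}\to(\fl^*)^{\zeta>0}$ and twist it by $\det(T_\zeta-T_Y)^{-1/2}$. Let $\cG_\zeta$ be the class of its pushforward to $[M_L/L]$. The square root exists after multiplication by $(\det N_L)^{1/2}$, which does not depend on $\zeta$.

For $x=x_p$ we have $p\in Y$. Let $T^<_p$ be the part of $T_pY$ of negative valuation, and define
\begin{equation}\label{defm}
m_p(\zeta)=\sg(\zeta)\,\sg(x_p)\,\hat a(T_p^<)\,\cG_\zeta|_p\in\mathbb Q(a^!,v).
\end{equation}
This function is $W_L$-invariant. It depends only on the signs of the weights of $M_L$ and $\fl$ at $\zeta$.

Let $W_\zeta\subset W_L$ be the stabilizer of $\zeta$, and let $\zeta'$ be a small generic perturbation of $\zeta$. The stack for $\zeta'$ is a flag bundle over the stack for $\zeta$. If $\mathcal T$ is the relative tangent bundle, then $T_{\zeta'}-T_\zeta=\mathcal T-\hbar\mathcal T^\vee$. The pushforward along the fibers is therefore the symmetrized $\chi_y$-genus $(-1)^{\mathrm{rk}\,\mathcal T}[W_\zeta]$, and
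\begin{equation}\label{divided}
m_p(\zeta')=[W_\zeta]\,m_p(\zeta).
\end{equation}

\begin{Proposition}\label{lattice}
For every fixed point $p$ and every slope $s$, we have $m_p(x_p)=1$ and
\[
\Ind^s_p=\sum_{\zeta\in(x_p+\Lambda)/W_L}z^{\zeta-x_p}\,v^{h(\zeta)-h(x_p)}\,m_p(\zeta).
\]
All nonzero terms other than that of $x_p$ have positive $\theta$-degree.
\end{Proposition}

\begin{proof}
Let $G_p\subset L$ be the centralizer of $\phi_p$. A fixed quasimap is determined by its equivariant bundle and its value at $\infty$. So the fixed locus is the disjoint union of the projective schemes
\[
F_d=\{g\in G_p/G_p^{d\ge0}\mid g^{-1}\tilde p\in M^{d\ge0}\},
\]
where $d\in\Lambda$ is taken modulo the Weyl group of $G_p$. Put $\zeta=x_p+d$. On $F_d$, a Chern root $\sw$ of \eqref{tangent} that comes from a character $e$ contributes the finite sum
\[
\sum_{j\ge1}\big(\sw q^j-\sw q^{e(d)+j}\big)
\]
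to the virtual tangent space $T_{\rm vir}$. Hence $T_{\rm vir}=U-\hbar U^\vee$, where $U$ is the contribution of $(\hbar^!)^{-1/2}N-\mathfrak g$. The rank of $U$ is $\langle\det N,d\rangle$, so we may distribute the sign in $V_p$ among the weights of $U$.

As in \cite{NO}, the factor $-\hat a(\sw-\hbar/\sw)$ tends to $v^{\pm1}$ when $\pm\val\sw>0$. So the weights of nonzero valuation contribute a power of $v$, whose exponent is minus the rank of the part of $T_{\rm vir}$ of negative valuation. By \eqref{hn}, this exponent is $h(\zeta)-h(x_p)$. The weights of valuation zero become
\[
T_\zeta-T_{x_p}=(T_\zeta-T_pY)+T_p^<,
\]
and their share of the sign is $\sg(\zeta)\sg(x_p)$.

On the other hand, $\cG_\zeta|_p$ is the symmetrized virtual Euler characteristic of the fiber
\[
\{g\in L/L^{\zeta\ge0}\mid g^{-1}\tilde p\in M_L^{\zeta>0}\},
\]
whose virtual tangent space is $T_\zeta-T_pY$. The weights that occur in the points of $G_p\tilde p$ take the value $\frac12$ at $x_p$. So the $\bT^!$-fixed locus of this fiber is the union of the $F_d$ with $x_p+d\in W_L\zeta$. The two virtual structure sheaves on $F_d$ agree, because the virtual tangent classes do \cite{Thomas}. The formula follows by localization.

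By stability, $F_d\ne\emptyset$ forces $d=0$ or $\theta(d)>0$. Since $F_0$ is a point with $T_{\rm vir}=0$, the other claims follow.
\end{proof}

Suppose that $X^!$ has finitely many fixed points. We call $s$ \emph{generic} if, for every $p$, the torus $\phi_p(\bA^!)$ acts trivially on the spaces $M_L$ and $\fl$ attached to $x_p$. The generic slopes form the complement of a locally finite arrangement, and $\Ind_p^s$ is constant on each component. Every component contains slopes
\begin{equation}\label{slope}
s=c\vk,\qquad c>0\ \text{irrational},
\end{equation}
so it is enough to study these. By Proposition \ref{lattice}, the index vertex of such a slope is unchanged if we restrict $\bA^!$ to $\CC^\times$ along $\vk$.

\emph{From here through section \ref{generic} we make this restriction, and we assume \eqref{slope} and} (A1)--(A4). Thus $\tft=\ft\oplus\RR\vk$, the second coordinate is $\nu$, and $x_p=c\gamma_p+\frac12\eta_p$ with $\eta_p\in\Lambda$.

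\subsection{A quadratic identity}
A \emph{corner} is a vertex $x$ of the arrangement induced by \eqref{arr} on the slice $\{\nu=c\}$. Since $c$ is irrational, the hyperplanes through $x$ meet in a line $x+\RR\gamma_x$ with $\nu(\gamma_x)=1$. Their linear parts are the weights of $N_L$ and the positive roots of $L$. They cut $\tft/\RR\gamma_x\cong\ft$ into \emph{local chambers} and their faces. For local chambers $C,D$, let $\delta(C,D)$ be the sum of $\delta_e$ over the linear parts that separate them. For a face $F$, let $FC$ be the chamber entered by moving slightly from $F$ towards $C$.

Every point of $Y$ is fixed by $\gamma_x$. By (A3), either $Y$ is empty, or $Y=\{p\}$. In the second case we choose $\tilde p\in M_L$. Then $e^{2\pi i(x-x_p)}$ fixes $\tilde p$, so $x\in x_p+\Lambda$. Conversely each $x_p$ is a corner, because $\tilde p$ has trivial stabilizer.

Put $m=0$ in the first case and $m=m_p$ in the second. By stability,
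\begin{equation}\label{positive}
m(C)\neq0\quad\Longrightarrow\quad\theta>0\ \text{ on }\ \overline C\setminus0 .
\end{equation}

Let $\mathcal F$ be the set of faces $F$ with $\theta<0$ on $\overline F\setminus0$, including $F=0$. Consider a rational function $f$ of $y\in T$, over $\mathbb Q(v)$, whose denominator is a product of binomials $1-by^e$, with $e$ among the linear parts above. For a local chamber $D$, expand $f$ in powers of those $y^{\pm e}$ whose exponent is negative on $D$. Let $\CT_D f$ be the constant term.

The alternating sum in the next lemma is a variant of the Dynkin element of \cite{AM}. By an exponential polynomial in $k$ we mean a linear combination of sequences $k^jb^k$ with $b\ne0$.

\begin{Lemma}\label{dynkin}
The sequence $\sum_{F\in\mathcal F}(-1)^{\dim F}\CT_{FC}(y^{k\theta}f)$ is an exponential polynomial in $k\in\ZZ$. For $k\gg0$ it equals $\CT_C(y^{k\theta}f)$.
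\end{Lemma}

\begin{proof}
If $\overline D$ contains a vector $\beta$ with $\theta(\beta)<0$, then $\CT_D(y^{k\theta}f)=0$ for $k\gg0$, since the exponents of the expansion are bounded above on $\beta$. This proves the second claim.

Let $\mathcal D$ be the alternating sum of the expansions of $f$ in the chambers $FC$. Take a line $\ell$ of the local arrangement with $\theta|_\ell\ne0$. Let $g_\ell$ be the product of the factors of the denominator with $e|_\ell\neq0$. We claim that $g_\ell\mathcal D=0$.

The expansion of $g_\ell f$ in $FC$ depends only on the face $K\supset F$ of the arrangement of hyperplanes containing $\ell$. By induction on $\dim K$, it suffices to show that $\sum(-1)^{\dim F}=0$, where $F\in\mathcal F$ runs over the faces in $\overline K$. The nonzero faces in this sum correspond to the bounded cells of the nonempty polyhedron $\overline K\cap\{\theta=-1\}$, which is subdivided into cells containing no line. The bounded cells form a deformation retract, so the sum is $1-1=0$.

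At a common zero of the $g_\ell$, consider the $e$ whose factors vanish. Their common kernel is spanned by lines of the arrangement, and $\theta$ vanishes on each of these lines. So $\theta$ lies in the span of these $e$. Hence $y^\theta$ takes finitely many values on the common zeros. By the Nullstellensatz, a nonzero polynomial in $y^\theta$ annihilates $\mathcal D$, which proves the first claim.
\end{proof}

\begin{Proposition}\label{quadratic}
Let $J(C,C')=\sum_{F\in\mathcal F}(-1)^{\dim F}v^{\delta(FC,C)+\delta(FC,C')}$. Then $J(C,C')=0$ unless $\theta\ge0$ on $C'$, and
\[
\sum_{u\in W_L}J(C,uC')=(1-\hbar)^l\,m(C)\,m(C').
\]
\end{Proposition}

\begin{proof}
Let $f_{C,C'}=\sg(C)\sg(C')\,\hat a(T_C+T_{C'}-T_Y+\ft)$. Explicitly,
\[
f_{C,C'}=\frac{(-1)^{\dim N_L}}{(v-v^{-1})^l}\prod_\rho\frac{v-y^\rho}{1-vy^\rho}\prod_\alpha\frac{1-\hbar y^\alpha}{\hbar-y^\alpha},
\]
where the products run over the weights of $M_L$ and the roots of $L$ that are positive on both chambers. It follows that
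\[
\CT_Df_{C,C'}=(-v)^{\dim L-\dim N_L}(1-\hbar)^{-l}\,v^{\delta(D,C)+\delta(D,C')} .
\]
If $Y$ is a point, then $\dim L=\dim N_L$. The expansions of $f_{C,C'}$ in $C$ and $C'$ coincide, so Lemma \ref{dynkin} gives the first claim. For the second, it suffices by the same lemma to prove that
\begin{equation}\label{largek}
\sum_{u\in W_L}\CT_C\big(y^{k\theta}f_{C,uC'}\big)=m(C)\,m(C')\,(\theta|_p)^k\qquad\text{for }k\gg0.
\end{equation}
Here $\theta|_p$ is the weight at $p$ of the line bundle given by $\theta$, and the right side is $0$ if $Y=\emptyset$.

We twist $\cG_C$ by $(\det N_L)^{1/2}$ and $\cG_{C'}$ by its inverse to obtain integral classes, and suppress these factors. Let $\mathsf K=\extpow(\hbar\fl)^\vee$ be the Koszul class of $\mu$ on $M_L$. For a class $f$ on $[M_L/L]$, set
\[
a_k(f)=\CT_C\big(y^{k\theta}f\,\hat a(T_C+\ft)/\mathsf K\big).
\]
Since $\cG_{C'}=\mathsf K\sum_u\hat a(T_{uC'}-T_Y)$, the left side of \eqref{largek} is $\sg(C)\sg(C')a_k(\cG_{C'})$.

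The number $a_k(\mathsf K)$ is the Euler characteristic of $\cG_C\otimes\theta^k$ on the stack. For $k\gg0$ it can be computed on the semistable locus, where it equals $\cG_C|_p\,(\theta|_p)^k$. Moreover, $\cG_{C'}-\cG_{C'}|_p\,\mathsf K$ is a combination of coherent sheaves on $\mu^{-1}(0)$ with unstable support. If $Y=\emptyset$, the same holds for $\cG_{C'}$. It remains to show that $a_k$ vanishes on such a sheaf for $k\gg0$.

We use the matrix factorization that underlies dimensional reduction \cite{Isik}. Consider the invariant function $\mathcal W(\mathbf x,\Xi)=\langle\mu(\mathbf x),\Xi\rangle$ on $vM_L\oplus\hbar^{-1}\fl$. Pull back to this space a finite equivariant free resolution $F_\bullet$ of the sheaf. Since $\mathcal W$ annihilates its homology, \cite[Theorem 7.1]{Eis} extends the differential by higher homotopies to an odd operator $\partial$ with $\partial^2=\mathcal W$. The homotopies can be chosen equivariant, as the group is reductive.

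On $\{\mathcal W=0\}$, the operator $\partial$ is exact wherever $F_\bullet$ is exact. It is also exact wherever $d\mathcal W\ne0$, as one sees by differentiating $\partial^2=\mathcal W$. At the remaining points, $\mathbf x$ is unstable and $\Xi\mathbf x=0$. Then $\Xi$ lies in the optimal destabilizing parabolic subalgebra of $\mathbf x$ \cite{Kempf}, so the pair $(\mathbf x,\Xi)$ is unstable.

The function $\mathcal W$ vanishes on $V=vM_L^{C>0}\oplus\hbar^{-1}\fl^{C>0}$. Up to a constant and a character of $T$,
\[
\hat a(T_C+\ft)/\mathsf K=\extpow(\fl^{C>0})^\vee\big/\extpow V^\vee .
\]
So $a_k(F_\bullet)$ is a multiple of the Euler characteristic of $F_\bullet|_V\otimes\theta^k$, twisted by a fixed character, on $[V/L^{C\ge0}]$. We may replace $F_\bullet|_V$ by the cohomology of $\partial$. The pushforward of this cohomology to $[(M_L\oplus\fl)/L]$ is a bounded coherent complex with unstable support. Its twist by $\theta^k$ has no invariants for $k\gg0$.
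\end{proof}

\section{Vector bundles on the Coulomb branch}\label{bundles}

\subsection{Nil-Hecke algebras}
We describe Webster's extended category \cite{W1} by divisibility conditions, in the spirit of \cite{GKV,Tel,Kly}.

Let $\Wt=\Wh\times\ZZ\vk$, and write $\tau^\lambda$ for its translations. Let $\mathcal P=\CC[\tft][\varepsilon,\mathsf m]$. The group $\Wt$ acts on affine functions $e-j$, which we identify with $e-j\varepsilon\in\mathcal P$. It fixes the mass parameter $\mathsf m$. A root hyperplane $H$ has an equation $\alpha_H$, a reflection $s_H$, and a Demazure operator $\partial_H=\alpha_H^{-1}(1-s_H)$. The nil-Hecke algebra $\mathcal H\subset\mathrm{Frac}(\mathcal P)\rtimes\Wt$ is generated by $\mathcal P$, $\Wt$, and the $\partial_H$.

From now on, $\xi$ and $\xi'$ denote points in open alcoves. Let $\Psi(\xi,\xi')$ be the product of $\rho-j\varepsilon+\mathsf m$ over the pairs $(\rho,j)$ in \eqref{arr} with $\rho(\xi')<j<\rho(\xi)$. Define
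\[
\cA(\xi,\xi')=\Big\{\sum f_ww\in\mathcal H\ \Big|\ \Psi(w\xi,\xi')\text{ divides the numerator of }f_w\text{ for all }w\Big\}.
\]
Since $\Psi(\xi,\xi'')$ divides $\Psi(\xi,\xi')\Psi(\xi',\xi'')$, we have $\cA(\xi',\xi'')\cA(\xi,\xi')\subset\cA(\xi,\xi'')$.

Suppose that two alcoves are adjacent along $H$. Then $\cA(\xi,\xi')$ contains $\Psi(\xi,\xi')\partial_H$ if $H$ is a root hyperplane, and $\Psi(\xi,\xi')$ otherwise. For general $\xi,\xi'$, let $\psi_w\in\cA(\xi,\xi')$ be $w$ followed by these elements along any minimal gallery from $w\xi$ to $\xi'$. Put $\|\xi\|=\sum_{e\in E}|e(\xi)|$.

\begin{Lemma}\label{basis}
We have
\[
\psi_w=\frac{\Psi(w\xi,\xi')}{\prod_H\alpha_H}\,w+\sum_{\|w'\xi-\xi'\|<\|w\xi-\xi'\|}f_{w'}w',
\]
where $H$ runs over the root hyperplanes separating $w\xi$ from $\xi'$. The $\psi_w$ form a left and a right $\mathcal P$-basis of $\cA(\xi,\xi')$. The same holds if all definitions are made with $\varepsilon=0$.
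\end{Lemma}

\begin{proof}
The other terms $w'$ are smaller in the Bruhat order, so they are reached from $w$ by a chain of reflections in separating hyperplanes. Such a reflection replaces $\omega=w\xi-\xi'$ by a point strictly between $\omega$ and $s_\alpha\omega$. This decreases the norm, which is convex and $W$-invariant and contains the term $|\alpha|$.

For $N=0$, the $\psi_w$ are the usual basis of $\mathcal H$ \cite{KK}. So in any element of $\mathcal H$, a term of maximal norm has its coefficient in $\mathcal P/\prod\alpha_H$. The factors of $\Psi$ involve $\mathsf m$ and are therefore prime to the $\alpha_H$. Thus a term of maximal norm in an element of $\cA(\xi,\xi')$ can be cancelled by a multiple of $\psi_w$, and we conclude by induction.
\end{proof}

Now let $\varepsilon=0$. Then $\mathcal H$ is a matrix algebra of size $|W|$ over its center, with matrix units in the nil-Hecke algebra of $W$. The center is the Coulomb branch algebra of $(\widetilde G,0)$ with $\mathsf m$ adjoined \cite{BFM,W1}. By \cite[Theorem 1]{Tel}, the massive Coulomb branch algebra of $(\widetilde G,N)$ consists of the elements $\sum f_\lambda\tau^\lambda$ of the center that remain in the center when $f_\lambda$ is multiplied by $\prod_\rho(\rho+\mathsf m)^{-\rho(\lambda)}$. Its quotient by $\mathsf m$ is $Z$.

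The weights that are trivial on $T$ only rescale each $Z_n$ with $n\ge0$ by the $n$th power of a fixed element, so we omit them. Teleman's condition can be checked in codimension one. There it says that $f_\lambda$ is divisible by $\Psi(\xi+\lambda,\xi)$, which is independent of $\xi$. Hence $Z$ is central in every $\cA(\xi,\xi)$.

From now on, $\cA$ denotes the specialization at $\varepsilon=\mathsf m=0$. Fix a small generic $o\in\ft$. Then $\cA(o,o)$ contains the nil-Hecke algebra of $W$, so it is a matrix algebra over $Z$. The symmetrizer $\mathbf e$ of $W$ is a primitive idempotent in it.

Let $k_e(\xi,\xi')$ be the signed number of hyperplanes of the family $e$ crossed from $\xi'$ to $\xi$. Thus $|k_e(\xi,\xi')-e(\xi-\xi')|<1$. We grade $\cA$ by $\pi_1(\widetilde G)$, and we give $fw$ the $v$-degree $2\deg f-\sum_\rho k_\rho(w\xi,\xi')$. Then $\psi_w$ has $v$-degree $\delta(w\xi,\xi')$.

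\begin{Lemma}\label{graded}
Choose $\xi,\xi'$ rational and generic in their alcoves, and filter $\cA(\xi,\xi')$ by $\|w\xi-\xi'\|$. For every translation $\lambda$ there is $\mathsf r_\lambda\in Z$, raising the filtration by at most $\|\lambda\|$, that acts on the associated graded as follows. Let $K$ be the chamber of $\{e=0\}_{e\in E}$ that contains $w\xi-\xi'$. Then $\mathsf r_\lambda\psi_w=\pm\psi_{\tau^{\lambda'}w}$ if $W\lambda\cap\overline K=\{\lambda'\}$, and $\mathsf r_\lambda\psi_w=0$ if this intersection is empty. In particular, $\cA(\xi,\xi')_{\ge0}$ is finitely generated over $Z_{\ge0}$.
\end{Lemma}

\begin{proof}
Let $\mathsf r_\lambda$ be the monopole operator of charge $\lambda$ \cite[\S6]{BFN}. Up to terms of smaller norm, it is
\[
\sum_{\lambda'\in W\lambda}\Psi(\xi+\lambda',\xi)\prod_{\alpha(\lambda')>0}\alpha^{-\alpha(\lambda')}\,\tau^{\lambda'},
\]
where $\alpha$ runs over all roots. The norms of $\lambda'$ and $w\xi-\xi'$ add exactly when $\lambda'\in\overline K$. In that case the numbers of crossed hyperplanes add too, so the leading coefficients in Lemma \ref{basis} match. Finite generation follows from Gordan's lemma.
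\end{proof}

\subsection{The bundles}
Let $\cE(\xi,\xi')$ be the coherent sheaf on $X$ defined by $\cA(\xi,\xi')/\nu$, and let $\cQ_\xi=\mathbf e\,\cE(\xi,o)$. For $w\in\Wh$ we have $\cQ_{w\xi}\cong z^{-w}\cQ_\xi$. The bundle $\cQ_o$ is trivial, and its character is $[W]$ times a power of $v$.

\begin{Proposition}\label{locfree}
The sheaves $\cQ_\xi$ and $\cO(1)$ are locally free, and
\[
\cE(\xi,\xi')=\cQ_\xi\otimes\cQ_{\xi'}^\vee,\qquad\cQ_{\xi+n\vk}=\cQ_\xi\otimes\cO(1)^{\otimes n}.
\]
At every fixed point, $\cQ_{-\xi}$ and $\cQ^\vee_\xi$ have the same $\bA$-character.
\end{Proposition}

\begin{proof}
We argue as for Poisson orders \cite{BG}. Lift $f\in Z$ to each $\cA(\xi,\xi)$ with $\varepsilon$ restored, and average the lift for $\xi=o$ so that it commutes with $\mathbf e$. The commutator with these lifts, divided by $\varepsilon$, gives a derivation $D_f$ of $\cA$ extending $\{f,\cdot\}$.

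For $f,g\in Z_n$, the derivation $(gD_f-fD_g)/g^2$ has degree zero and kills $\nu$. So the local Hamiltonian vector fields of $X$ lift to all our sheaves, compatibly with multiplication. These vector fields span the tangent bundle by (A4). A coherent sheaf with such lifts is locally free, since its Fitting ideals are stable under all vector fields.

This applies to $\cQ_\xi$, to the $\cO(n)$, and to the kernels and cokernels of the maps
\[
\cE(\xi,\xi')\to\mathcal Hom(\cQ_{\xi'},\cQ_\xi),\qquad\cQ_\xi\otimes\cO(1)\to\cQ_{\xi+\vk}.
\]
After inverting all $e\in E$, each $\cA(\xi,\xi')/\nu$ becomes the full skew group algebra, with $W$ acting freely. So these maps are isomorphisms on a dense open set, and hence everywhere.

For the last claim, consider the anti-automorphism that fixes functions and translations and sends $u\in W$ to $(-1)^{\ell(u)}u^{-1}$. At $\varepsilon=0$ it permutes the $\partial_H$ and fixes the center, and we have $\Psi(\xi,\xi')=\Psi(-\xi',-\xi)$. So it gives an $\bA$-equivariant isomorphism $\cE(\xi,o)\cong\cE(-o,-\xi)$.
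\end{proof}

\subsection{Euler characteristics}
For a fixed point $r\in X$, write $T_r^\vee X=P_r+\hbar P_r^\vee$, where $P_r$ consists of the weights of positive $\theta$-degree. Let $\lambda_r$ be the $\bA$-weight of $\cO(1)|_r$. Writing $\bA$-weights additively, put
\[
\nabla_r=\sum_{\sw\in P_r}\big[-\tfrac12,\tfrac12\big]\sw,\qquad\wt_r(\xi)=\nu(\xi)\lambda_r-\bar\xi .
\]
Euler characteristics on $X$ are defined by localization: $\chi(\mathcal V)=\sum_r\mathcal V|_r/\extpow T_r^\vee X$.

We interpret sums such as
\[
\sum_{d\in\Lambda}z^dv^{\delta(\xi+d,\xi')}=\sum_{d\in\Lambda}z^d\prod_{e\in E}v^{\delta_e|k_e(\xi,\xi')+e(d)|}
\]
as rational functions in the following way. First replace $z$ by a variable $\mathbf z\in\mathrm{Hom}(\Lambda,\CC^\times)$. Then cut $\Lambda$ into polyhedra on which the exponent is affine, and sum the geometric series. The result does not depend on the decomposition and is linear in the summand \cite{BP}. Its denominators are $1-\mathbf z^d\hbar^{\Delta(d)}$ for rays $d$, so (A2) allows us to set $\mathbf z=z$. A sum over $\Wh$ consists of $|W|$ such sums.

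\begin{Proposition}\label{monopole}
\begin{enumerate}
\item[(a)] If $\nu(\xi)\ge\nu(\xi')$, then
\[
\chi(\cQ_\xi\otimes\cQ^\vee_{\xi'})=(1-\hbar)^{-l}\sum_{w\in\Wh}z^wv^{\delta(w\xi,\xi')}.
\]
\item[(b)] The $\bA$-weights of $\cQ_\xi|_r$ lie in $\wt_r(\xi)+\nabla_r$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first prove (a) for $\xi+n\vk$ with $n\gg0$. The only cohomology is then $\cA(\xi,\xi')_n/\nu$. Consider the polynomial ring over $\CC[\ft]^W$ on the elements $\mathsf r_d$, for dominant rays $d$. By Lemma \ref{graded}, our module is finite over this ring, and $X$ is proper over its spectrum. The generators have nontrivial weights by (A2), so $\chi$ can be computed by localization on this affine space.

The class of the module does not change when we pass to the associated graded. By Lemma \ref{graded}, the associated graded is a direct sum of $\Lambda$-graded modules, each free over $\CC[\ft]$ on the lattice points of a polyhedron. This gives the formula.

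Next we study the dependence on $n$. Let $B(\xi)=\sum_d\mathbf z^dv^{\delta(\xi+d,\xi')}$ and $\omega=\xi-\xi'$, with $\nu(\omega)\geq0$. Choose generic numbers $\beta_e$ and a small $t>0$. The affine functions
\[
e(\,\cdot+\omega+t\vk)+t^2\beta_e,\qquad e\in E,
\]
define a simple arrangement in $\ft$ that misses $\Lambda$. They differ from $k_e+e$ by less than $1$, so the exponent of $v$ is affine on the lattice points of each region. Brion's theorem \cite{BP} gives $B=\sum_bB_b$. Here $b\subset E$ runs over the bases of $\ft^*$, and $B_b$ is the contribution of the $2^l$ simplicial cones at the vertex $x_b$ defined by $b$.

Let $\gamma_b\in\tft$ be the vector killed by $b$ with $\nu(\gamma_b)=1$. Then $x_b\to\nu(\omega)\gamma_b-\omega$ as $t\to0$. We need two facts.
\begin{itemize}
\item At $x_b$, the function attached to $e\notin b$ equals $(\nu(\omega)+t)e(\gamma_b)$ plus a fixed nonzero multiple of $t^2$. Its sign is the same for all $\xi+n\vk$ with $n\ge0$. Fix $n$ modulo a common denominator of the $\gamma_b$. Then $B_b(\xi+n\vk)$ is proportional to $\mathbf z^{n(\gamma_b-\vk)}v^{nj_b}$ for some constant $j_b$.
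\item Up to powers of $v$, the function $B_b$ is a sum of terms $\mathbf z^{x_b}\prod_i\mathbf z^{t_ig_i}/(1-\mathbf z^{g_i}v^{j_i})$, where the $g_i$ generate a cone and $0\le t_i\le1$. Each factor of the product is bounded at every infinity of the torus.
\end{itemize}

An individual $B_b$ may have a pole at $\mathbf z=z$. We therefore substitute $\mathbf z^d=z^d\exp(\epsilon\beta(d))$, with $\beta\in\ft^*$ generic, and take the coefficient of $\epsilon^0$. This introduces polynomial factors in $n$ and preserves the bounds.

So on each residue class, the right side of (a) is an exponential polynomial in $n\ge0$. The left side is one too, by localization. They agree for $n\gg0$, and hence term by term. This proves (a).

It also gives the following, for every $\lambda\in\pi_1(G)$ and every generic cocharacter $\sigma$ of $\bA$. The sum of the localization terms with $\lambda_r=\lambda$, expanded in increasing $\sigma$-degree, starts in degree at least $\sigma(\nu(\omega)\lambda-\bar\omega)$. The leading coefficient of each term has sign $(-1)^l$, so there is no cancellation, and each term obeys the same bound.

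Take $\xi'=-\xi$, and let $a$ be the lowest $\sigma$-degree in $\cQ_\xi|_r$. By Proposition \ref{locfree},
\[
2a+\sum_{\sw\in P_r}|\sigma(\sw)|\ \ge\ 2\sigma(\wt_r\xi).
\]
This is (b) for $\nu(\xi)\ge0$. The general case follows by twisting with $\cO(1)$.
\end{proof}

\section{Stable envelopes}\label{envelopes}

\subsection{Conventions}
Let $\Attr(r)\subset X$ be the Bia\l ynicki-Birula cell of $\theta$ whose coordinates have the weights $P_r$. Let $\preceq$ be the order generated by the relations $r'\preceq r$ for $r'\in\overline{\Attr(r)}$, and let $\Attr^f(r)=\bigcup_{r'\preceq r}\Attr(r')$. Since $\cO(1)$ is ample,
\begin{equation}\label{ample}
r'\prec r\quad\Longrightarrow\quad\theta(\lambda_{r'})>\theta(\lambda_r).
\end{equation}

\begin{Definition}\label{defstab}
For $s=c\vk$, the stable envelope $\stab^s(r)\in K_\bT(X)$ is the class such that:
\begin{itemize}
\item it is supported on $\Attr^f(r)$;
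\item its restriction to $r$ is $\extpow(\hbar P_r^\vee)$;
\item the $\bA$-weights of its restriction to $r'$ lie in $\nabla_{r'}+c(\lambda_{r'}-\lambda_r)-\frac12\det P_r$.
\end{itemize}
\end{Definition}

As $c$ is irrational, there is at most one such class \cite[\S9]{Ok}. We prove existence below, without assuming that $X$ has a polarization. If a polarization $T^{1/2}X$ is given, then $\stab^s(r)$ is, up to a monomial, the stable envelope of \cite{Ok} of slope $\cO(1)^c\otimes(\det T^{1/2}X)^{1/2}$. This twist is the shift from $s$ to $s+1$ in \cite{DS}, and our normalization is that of \cite[Theorem 3]{DS}.

\subsection{Induced sheaves}
Fix a corner $x$. Its stabilizer $\Wh_x\subset\Wh$ maps isomorphically onto $W_L$. Let $C(\xi)$ be the local chamber containing $x-\xi$. For each local chamber $C$, choose $\xi_C$ close to $x$ with $\nu(\xi_C)=c$ and $C(\xi_C)=C$. Then
\begin{equation}\label{gate}
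\delta(\xi_C,\xi)=\delta(C,C(\xi))+\delta(x,\xi).
\end{equation}
Let $R\subset\bigoplus_{C,C'}\cA(\xi_C,\xi_{C'})/\nu$ be the subalgebra of elements supported on $\Wh_x$. It has a $\CC[\ft]$-basis consisting of the $\psi_u$ with $u\in\Wh_x$, and it has $\bA$-weight zero. It acts on the right on $\cQ=\bigoplus_C\cQ_{\xi_C}$.

Proposition \ref{monopole}(b) remains valid when $\xi$ moves to the boundary of its alcove. So the lowest $\theta$-degree that it allows in $\cQ^\vee|_r$ occurs only in the weight $-\wt_r(x)-\frac12\det P_r$. Let $S_r=\bigoplus_CS_r(C)$ be this weight space. It is a left $R$-module. We say that $r$ is \emph{tight at $x$} if $S_r\ne0$. Applying the same bound at the points of $x-C$ near $x$, we see that
\begin{equation}\label{bounded}
S_r(C)\ne0\quad\Longrightarrow\quad\theta\ge0\ \text{ on }C.
\end{equation}

\begin{Lemma}\label{induced}
Let $S=\bigoplus_CS(C)$ be a finite-dimensional $\bT$-graded $R$-module with a single $\bA$-weight $\beta$. Suppose that $S(C)=0$ unless $\theta\ge0$ on $C$, and let $\cM=\cQ\otimes_RS$.
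\begin{enumerate}
\item[(a)] After replacing any given $\xi$ by $\xi-n\vk$ with $n\gg0$, we have
\[
H^*(X,\cM\otimes\cQ_\xi^\vee)=\bigoplus_{w\in\Wh/\Wh_x}z^wv^{\delta(x,w^{-1}\xi)}\,S\big(C(w^{-1}\xi)\big),
\]
concentrated in degree zero.
\item[(b)] The $\bA$-weights of the class $[\cM]|_r$ lie in $\wt_r(x)+\nabla_r+\beta$.
\item[(c)] The sheaf $\cM$ is supported on the union of the sets $\Attr^f(r)$ with $r$ tight at $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
There is a minimal gallery from any $\xi_C$ to any $\xi'$ that passes through $\xi_{C(\xi')}$. So by Lemma \ref{basis},
\[
\bigoplus_C\cA(\xi_C,\xi)/\nu=\bigoplus_{w\in\Wt/\Wh_x}\psi_w\,1_{C(w^{-1}\xi)}R,
\]
where $1_C\in R$ is the idempotent of $C$. Together with \eqref{gate} and Serre's theorem, this gives (a).

It also shows that $\cQ\otimes_R-$ is exact. A graded projective resolution of $S$ therefore gives a resolution of $\cM$ by sums of bundles $z^\beta v^j\cQ_{\xi_C}$. By Proposition \ref{monopole}(b), the weights of every $\mathrm{Tor}_i(\cM,\cO_r)$ lie in the polytope in (b). Only finitely many of these groups are nonzero, since $X$ is smooth. This proves (b).

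The $\theta$-degrees in (a) are bounded below. So the functions of negative $\theta$-degree act nilpotently on $\cM$, and $\cM$ is supported on $\bigcup_r\Attr(r)$.

Let $r$ be a maximal fixed point in the support. Near $r$, the sheaf is supported on $\Attr(r)$. Hence $[\cM]|_r=f\cdot\extpow(\hbar P_r^\vee)$ for a Laurent polynomial $f$. We have $f\ne0$, because $f/\extpow P_r$ is the character of a nonzero module. So the Newton polytope of $[\cM]|_r$ contains a translate of $\nabla_r$, and it must equal the polytope in (b). Its vertex of highest $\theta$-degree then comes from a weight of $\cQ|_r$, which means that $r$ is tight.
\end{proof}

\subsection{Construction of the stable envelopes}
With $m$ as in Proposition \ref{quadratic}, define
\[
I(\xi)=\sum_{w\in\Wh/\Wh_x}z^wv^{\delta(x,w^{-1}\xi)}\,m\big(C(w^{-1}\xi)\big).
\]
By \eqref{positive}, this is the expansion of a rational function in increasing $\theta$-degree. For the same reason,
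\begin{equation}\label{leading}
I(\xi_C)=m(C)+\text{terms of positive $\theta$-degree}.
\end{equation}

\begin{Proposition}\label{construction}
If $Y=\emptyset$, then no fixed point is tight at $x$. If $x=x_p$, then exactly one fixed point $r=r(p)$ is tight at $x$. In that case, $\ch S_r(C)=g\,m(C)$ for a monomial $g$ independent of $C$, the sheaf $\cQ\otimes_RS_r$ has class $\stab^s(r)$, and
\begin{equation}\label{pairing}
\chi\big(\stab^s(r)\otimes\cQ_\xi^\vee\big)=g\,I(\xi)\qquad\text{whenever }\nu(\xi)\le c .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: an auxiliary class.} Let
\[
\Pi_C=\sum_{F\in\mathcal F}(-1)^{\dim F}v^{\delta(FC,C)}\,[\cQ_{\xi_{FC}}].
\]
For $\nu(\xi)\le c$, Proposition \ref{monopole}(a) and \eqref{gate} give
\[
\chi(\Pi_C\otimes\cQ_\xi^\vee)=(1-\hbar)^{-l}\sum_{w\in\Wh}z^wv^{\delta(x,w^{-1}\xi)}J\big(C,C(w^{-1}\xi)\big).
\]
By Proposition \ref{quadratic}, only polyhedra whose rays satisfy $\theta\geq0$ contribute. By (A2), the sum then converges as a series in increasing $\theta$-degree whose coefficients are Laurent series in $v$. So we may sum first over the cosets of $\Wh_x$. Proposition \ref{quadratic} gives
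\begin{equation}\label{pi}
\chi(\Pi_C\otimes\cQ_\xi^\vee)=m(C)\,I(\xi).
\end{equation}

\emph{Step 2: counting the tight points.} In this step we set $v=1$. If $x=x_p$, then $I(\xi-n\vk)=z^{n\bar\gamma_p}I(\xi)$, because $C(\cdot)$ is invariant under translation by $\gamma_p$. Group the localization terms of \eqref{pi} according to the value $\lambda$ of $\lambda_r$. Varying $n$, we see that the group with $\lambda=\bar\gamma_p$ sums to $m(C)I(\xi)$, and that all other groups sum to zero. If $Y=\emptyset$, every group sums to zero.

Take $\xi=-\xi_{C'}$, so that $\cQ^\vee_\xi$ has the same restrictions as $\cQ_{\xi_{C'}}$. Expand in \emph{decreasing} $\theta$-degree. By \eqref{bounded}, $S_r(FC)=0$ for $0\neq F\in\mathcal F$. So the term of $r$ is
\[
(-1)^l\dim S_r(C)\dim S_r(C')\,z^{2\wt_r(x)}+\text{lower terms}.
\]
Taking $C=C'$, we see that a group with sum zero contains no tight point.

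Now let $x=x_p$. For the group $\lambda=\bar\gamma_p$ we have $2\wt_r(x)=-\bar\eta_p$. The function $I(\xi)$ is a combination of sums over translated cones with no lattice points on their boundaries. By Stanley reciprocity \cite[Chapter 4]{BR}, its expansion in decreasing degree is
\[
(-1)^l\sum_{w\in\Wh/\Wh_x}z^w\,m\big(-C(w^{-1}\xi)\big).
\]
If the term of $w$ is nonzero, then $w^{-1}(-x)-x$ lies in the closure of a local chamber with $m\ne0$. Modulo $\gamma_p$, this vector has $\theta$-degree $-\theta(w)-\theta(\eta_p)$. By \eqref{positive}, we get $\theta(w)\le-\theta(\eta_p)$, with equality only for the coset of $\tau^{-\eta_p}$. That coset contributes $m(C')$. Therefore
\begin{equation}\label{squares}
\sum_r\dim S_r(C)\dim S_r(C')=m(C)\,m(C')\big|_{v=1}.
\end{equation}

Let $C_0$ be a local chamber whose closure contains the image of $x_p$. By \eqref{divided} and Proposition \ref{lattice}, $m(C_0)=[W_{x_p}]$. No weight of $N_L$ separates the chambers $uC_0$ for $u\in W_{x_p}$, so the nil-Hecke algebra of $W_{x_p}$ acts on $S_r(C_0)$. Hence $\ch S_r(C_0)$ is $[W_{x_p}]$ times a Laurent polynomial with nonnegative integer coefficients.

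Now \eqref{squares} for $(C_0,C_0)$ shows that $S_r(C_0)\ne0$ for exactly one $r$, and that $\ch S_r(C_0)=g\,m(C_0)$ with $g$ a monomial. The case $(C,C_0)$ gives $\dim S_r(C)=m(C)|_{v=1}$. The case $(C,C)$ then shows that no other point is tight.

\emph{Step 3: the class of the sheaf.} Restore $v$, take $C=C_0$ and $\xi=\xi_{C'}$ in \eqref{pi}, and expand in increasing degree. Every localization term starts in $\theta$-degree at least $0$, and only the tight point contributes in degree $0$. By \eqref{leading}, $m(C')$ is a fixed multiple of $\ch S_r(C')$. So $\ch S_r=g\,m$.

Let $\cM=\cQ\otimes_RS_r$. By Lemma \ref{induced}(a) and \eqref{pi}, the classes $[\cM]$ and $g\,\Pi_{C_0}/m(C_0)$ have the same pairing with $\cQ^\vee_{\xi-n\vk}$ for $n\gg0$. Both pairings are exponential polynomials in $n$, so they agree for all $n$. This proves \eqref{pairing} for $\cM$.

Parts (b) and (c) of Lemma \ref{induced} give the third and first conditions of Definition \ref{defstab}. They also give $[\cM]|_r=f\cdot\extpow(\hbar P_r^\vee)$ with $f\in\ZZ[v^{\pm1}]$. For $\xi=\xi_{C_0}$, the lowest terms of \eqref{pairing} read $f\ch S_r(C_0)=g\,m(C_0)$. Hence $f=1$.
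\end{proof}

\subsection{The bijection on fixed points}
The family $\mathcal X=\mathrm{Proj}\,Z_{\ge0}\to\mathrm{Spec}\,\CC[\nu]$ is flat, hence smooth along $X$. Each fixed point $r$ lies on a unique curve of $\bA$-fixed points of $\mathcal X$, which is transversal to $X$. This curve is $\CC^\times_v$-invariant. So its image in $\tft_\CC/W$ lies in the image of a line $\CC\gamma_r$ with $\nu(\gamma_r)=1$.

\begin{Proposition}\label{bijection}
The map $p\mapsto r(p)$ is a bijection between the fixed points of $X^!$ and of $X$. It is characterized by $W\gamma_{r(p)}=W\gamma_p$, so it does not depend on $c$.
\end{Proposition}

\begin{proof}
Fix $r$. Let $\varphi(\xi)$ be the lowest $\theta$-degree in $\cQ^\vee_\xi|_r$, plus $\theta(\wt_r\xi)$. This function is periodic and is affine on each alcove. We extend it to $\tft$ by taking lower limits.

The $\cQ_\xi$ extend to vector bundles near $X$ in $\mathcal X$, since they extend flatly. Move $r$ slightly along its curve. The $\bA$-module $\cQ_\xi^\vee|_r$ then splits into generalized eigenspaces $U_\gamma(\xi)$ of $\CC[\tft]$, indexed by $\gamma\in W\gamma_r$. Accordingly $\varphi=\min_\gamma\varphi_\gamma$, where each $\varphi_\gamma$ is periodic.

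Let $\gamma'$ be any rational vector with $\nu(\gamma')=1$ that is killed by all the weights $\rho\in E$ that kill $\gamma$. If $\xi'-\xi\in\RR\gamma'$, then $\Psi(\xi,\xi')\Psi(\xi',\xi)$ does not vanish at $\gamma$. So $\Psi(\xi,\xi')\in\cA(\xi,\xi')$ identifies $U_\gamma(\xi)$ with $U_\gamma(\xi')$. Thus $\varphi_\gamma$ is affine along $\gamma'$. Being periodic, it is constant along $\gamma'$.

It follows that $\varphi$ attains its global minimum on the slice $\{\nu=c\}$, and hence at a corner $x$. Let $S$ be a nonzero $\bA$-weight space of lowest $\theta$-degree in $\cQ^\vee|_r$ for this corner. By minimality, $\theta(\wt_r\gamma_x)=0$, and $\theta\ge0$ on every $C$ with $S(C)\ne0$.

The sheaf $\cQ\otimes_RS$ has a nonzero evaluation map to $\cO_r$, so $r$ lies in its support. By Lemma \ref{induced}(c) and Proposition \ref{construction}, we may translate $x$ so that $x=x_p$, and then $r\preceq r(p)$. Moreover $\theta(\lambda_r)=\theta(\bar\gamma_p)=\theta(\lambda_{r(p)})$. So $r=r(p)$ by \eqref{ample}, which proves surjectivity.

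Now let $r=r(p)$ for any $p$. Tightness means that $\varphi$ attains its global minimum at $x_p$. By \eqref{positive} and $\ch S_r=g\,m$, the only nearby minima lie on the line $x_p+\RR\gamma_p$. Choose $\gamma$ with $\varphi_\gamma(x_p)=\varphi(x_p)$. Then every vector $\gamma'$ as above equals $\gamma_p$, which forces $\gamma=\gamma_p$. Injectivity follows from (A3).
\end{proof}

\section{Index vertex and stable envelopes}\label{theorems}

\subsection{Generic slopes}\label{generic}
Let $T_p^+\subset T_pX^!$ be the sum of the weight spaces that are positive on $\vk$. Define
\[
k_p(s)=\sum_{\sw\in T^+_p}\sn(\val\sw).
\]

\begin{Theorem}\label{main}
Assume (A1)--(A4), and let $s=c\vk$ be generic, with $c>0$ irrational. Then all stable envelopes of slope $s$ exist on $X$, and for every fixed point $p\in X^!$,
\[
\chi\big(X,\stab^s(r(p))\big)=\hbar^{k_p(s)}\,\Ind^s_p .
\]
\end{Theorem}

\begin{proof}
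Existence follows from Propositions \ref{construction} and \ref{bijection}. For $x=x_p$, we have
\[
I(o)=\frac1{|W_L|}\sum_{\zeta\in x_p+\Lambda}z^{\zeta-x_p}\sum_{u\in W}v^{\delta(\zeta,uo)}\,m_p(\zeta-uo).
\]
The stabilizer of $\zeta$ in $W$ lies in $W_L$, so it is $W_\zeta$. By \eqref{divided}, $m_p(\zeta-uo)=[W_\zeta]m_p(\zeta)$ for all $u$.

A hyperplane counted by $\delta(\zeta,uo)$ is either counted by $\delta(\zeta,0)$, or is a root hyperplane through $0$ that does not contain $\zeta$. Summing over $u$ gives the Poincar\'e polynomial of $W/W_\zeta$ in $\hbar^{-1}$, namely
\[
\sum_{u\in W}v^{\delta(\zeta,uo)}=|W_\zeta|\,v^{h(\zeta)}\,[W]/[W_\zeta].
\]
Hence $I(o)=[W]\,v^{h(x_p)}\,\Ind_p^s$ by Proposition \ref{lattice}.

Replacing $c$ by $c+n$ replaces $x_p$ by $x_p+n\gamma_p$, and leaves the local model unchanged. So the same computation gives
\[
I(o-n\vk)=[W]\,z^{n\bar\gamma_p}\,v^{h(x_p+n\gamma_p)}\,\Ind^{s+n\vk}_p\qquad\text{for }n\geq0 .
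\]

By \eqref{tangent} and \eqref{hn}, $h(x_p)$ is the sum of $\sn(\val\sw)$ over the weights of $T_pX^!$, up to the contribution of the weights of $M$ that are trivial on $T$. That contribution is affine in $n$. A weight of $T_p^+$ has a valuation $a\notin\ZZ$, and its symplectic partner has valuation $-1-a$. Since
\[
\sn(a)+\sn(-1-a)=\lceil a\rceil+2\,\sn(a),
\]
the difference $h(x_p+n\gamma_p)-2k_p(s+n\vk)$ is affine in $n$.

Put $r=r(p)$. The bundle $\cQ^\vee_{o-n\vk}$ has class $[W]\,\cO(n)$, up to a fixed power of $v$. So \eqref{pairing} gives monomials $g_0,g_1$ with
\[
\chi\big(\stab^s(r)\otimes\cO(n)\big)=g_0\,g_1^n\,\hbar^{k_p(s+n\vk)}\,\Ind_p^{s+n\vk}\qquad\text{for all }n\ge0 .
\]
For $n\gg0$, the exponent $k_p$ vanishes, and the lowest term on the right is $g_0g_1^n$. By \eqref{ample}, the lowest term on the left is $(\cO(1)|_r)^n$. So $g_0=1$, and the theorem is the case $n=0$.
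\end{proof}

\begin{Corollary}
Let $X^!$ be the cotangent bundle of the full flag variety. The identity $\Ind_p^s=\chi(\stab^s(r(p)))$ of \cite{DS} holds for all generic slopes with $s_1,\dots,s_{n-1}>0$. It holds for every other generic slope after passing to the Springer resolution on which that slope is ample.
\end{Corollary}

\begin{proof}
For regular $\vk$, the variety $X$ is the Springer resolution attached to the Weyl chamber of $\vk$ \cite{BFNline}. Each weight of $T^+_p$ is $a$ or $a/\hbar^!$, where $a$ is a root that is positive on $s$. Its valuation exceeds $-1$, so $k_p(s)=0$. Both sides are locally constant in $s$.
\end{proof}

\subsection{Non-generic slopes}
We return to the full torus $\bA^!$, and let $s$ be arbitrary. Choose a chamber $\mathfrak C$ of $X^!$ whose closure contains $s$. Let $s'=c\vk\in\mathfrak C$ be a generic slope as in \eqref{slope}, with $s'-s\in\mathfrak C$ small.

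Let $Y$ be the local model at the point $x_p$ of slope $s$. For each fixed point $p'\in Y$ we choose $\tilde p'\in M_L$, so that $x_{p'}\in x_p+\Lambda$. The index limit of $\prod_{\sw\in T^+_{p'}}\prod_{j\ge0}(1-q^{j+1}\sw)/(1-q^j\hbar^!\sw)$ is
\[
\Phi^s_{p'}=\hbar^{k_{p'}(s)}\prod_{\sw\in T^+_{p'}\cap T^<_{p'}}\frac{1-\sw}{1-\sw/\hbar}.
\]
Let $j_{p'}$ be the number of factors in the last product, and put
\[
\mathsf H_{p'}=\sg(x_{p'})\,(-v)^{-j_{p'}}\,v^{h(x_{p'})-2k_{p'}(s)}\,z^{x_{p'}-x_p}.
\]

The variety $Y$ is polarized by $vN_L-\fl$, so it has stable envelopes $\stab_Y$ for the chamber $\mathfrak C$ \cite{Ok,Ok2}. We twist them by $(\det N_L)^{1/2}$ and normalize them by $\stab_Y(p')|_{p'}=\hat a(T^-_{p'}Y)^{-1}$, where $T^-$ is the repelling part. We take as slope a small multiple of $\theta$. Then the entries of the unitriangular matrix
\[
\widetilde A_{p',p''}=\frac{\stab_Y(p')|_{p''}}{\stab_Y(p'')|_{p''}}
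\]
are bounded at every infinity of $\bA^!$. We choose the sign of the slope so that $\widetilde A\to1$ as $a^!\to0$ in the chamber $\mathfrak C$.

\begin{Theorem}\label{walls}
Assume (A1)--(A4) for this $\vk$. Then
\[
\Phi_p^s\,\Ind^s_p=\sum_{p'\in Y^{\bT^!}}\frac{\mathsf H_{p'}}{\mathsf H_p}\,\widetilde A_{p',p}\ \chi\big(X,\stab^{s'}(r(p'))\big).
\]
\end{Theorem}

\begin{proof}
For $\zeta\in x_p+\Lambda$, let $g_{p'}(\zeta)=\cG_\zeta|_{p'}\,\hat a(T^-_{p'}Y)$. We have
\[
\hat a(T^-_{p'}Y-T^<_{p'})=(-v)^{-j_{p'}}\hbar^{-k_{p'}(s)}\,\Phi^s_{p'} .
\]
So by \eqref{defm} and Proposition \ref{lattice},
\begin{equation}\label{wallsum}
\sum_{\zeta\in(x_p+\Lambda)/W_L}\sg(\zeta)\,z^{\zeta-x_p}v^{h(\zeta)}\,g_{p'}(\zeta)=\mathsf H_{p'}\,\Phi^s_{p'}\,\Ind^s_{p'} .
\end{equation}
The localization formula for $g_{p'}(\zeta)$ involves only factors $\hat a(\sw-\hbar/\sw)$. Hence $g_{p'}(\zeta)$ is bounded at every infinity of $\bA^!$.

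The space $M_L^{\zeta>0}$ is contracted by a small perturbation of $\zeta$ whose $\bA^!$-component lies in $\mathfrak C$. So $\cG_\zeta$ is supported on the attracting set of $Y$. It is therefore a combination $\sum b_{p'}\stab_Y(p')$ with Laurent polynomial coefficients, that is,
\[
g_{p''}(\zeta)=\sum_{p'}b_{p'}\widetilde A_{p',p''}.
\]
The matrix $\widetilde A^{-1}$ is bounded, so the $b_{p'}$ do not depend on $a^!$. Letting $a^!\to0$ gives $b_{p'}=\lim g_{p'}(\zeta)$.

The same limit turns $\Phi^s_{p'}\Ind^s_{p'}$ into $\hbar^{k_{p'}(s')}\Ind^{s'}_{p'}$. The result now follows from \eqref{wallsum} and Theorem \ref{main}.
\end{proof}

\subsection{Rationality}
The last theorem needs neither the Coulomb branch nor isolated fixed points.

\begin{Theorem}\label{rational}
Assume only (A1). For every $\bT^!$-fixed point $p\in X^!$ and every slope $s$, the series
\[
\Ind^s_p\cdot\prod_d\big(1-z^d\hbar^{\Delta(d)}\big)
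\]
is a Laurent polynomial in $z$ over $\mathbb Q(a^!,v)$. Here $d$ runs over the dominant rays with $\theta(d)>0$.
\end{Theorem}

\begin{proof}
Write the formula of Proposition \ref{lattice} as a sum over all $\zeta\in x_p+\Lambda$, with weights $|W_\zeta|/|W_L|$. Split it according to the face $K$ of the arrangement $\{e=0\}_{e\in E}$ in $\tft$ that contains $\zeta$. On each part, $W_\zeta$ and $m_p(\zeta)$ are constant, and
\[
h(\zeta+d)=h(\zeta)+2\Delta(d)\qquad\text{for }d\in\overline K\cap\Lambda .
\]
The set $K\cap(x_p+\Lambda)$ is a finitely generated module over the monoid generated by the rays in $\overline K$. So its contribution is rational, with denominator $\prod(1-z^d\hbar^{\Delta(d)})$ taken over these rays. The rays lie in one closed Weyl chamber, so they are pairwise non-conjugate.

If $m_p\ne0$ on this part, then $M_L^{\zeta>0}$ contains a stable point. This space lies in $M^{d\ge0}$ for each of these rays, so $\theta(d)>0$.
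\end{proof}

\section{Example: \texorpdfstring{$T^*\mathbb P^2$}{T*P2}}
Let $G=(\CC^\times)^2$, let $N$ have weights $e_1$, $e_2$ and $\nu-e_1-e_2$, and let $\theta=e_1+2e_2$. Then $X^!$ is the minimal resolution of the $A_2$ singularity, and $X=T^*\mathbb P^2$. Put $b=\lfloor c-\frac12\rfloor$, so that $b\ge-1$.

\subsection{Index vertex}
Let $p$ be represented by $(1,1,0)\in N$. Then $x_p=(\frac12,\frac12,c)$, and $m_p$ is the characteristic function of the positive quadrant. For $d\ge0$ with $|d|=d_1+d_2$, we have
\[
h(x_p+d)-h(x_p)=|d|+\big||d|-b\big|-|b|.
\]
The only weight of $T_p^+$ is $a^!(\hbar^!)^{-3/2}$. So $k_p=1$ for $c<\frac12$, and $k_p=0$ otherwise. In both cases, Proposition \ref{lattice} gives
\begin{equation}\label{exind}
\hbar^{k_p}\,\Ind^s_p=\sum_{d_1,d_2\ge0}z_1^{d_1}z_2^{d_2}\,\hbar^{\max(0,\,|d|-b)} .
\end{equation}

\subsection{Stable envelope}
The cell of $r=r(p)$ is the affine plane in $\mathbb P^2$, with coordinates of weights $z_1,z_2$. Let $H$ be the line at infinity, with fixed points $r_1,r_2$. The bundle $\cO(1)=\cO(H)$ has $\bA$-weights $1,z_1,z_2$ at $r,r_1,r_2$.

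Let $\Sigma$ be the union of $\mathbb P^2$ and the conormal bundle of $H$. The class of $\cO_\Sigma(bH)$ restricts to $(1-\hbar/z_1)(1-\hbar/z_2)$ at $r$ and to $z_1^b(1-\hbar)(1-\hbar z_1/z_2)$ at $r_1$. The restriction at $r_2$ is symmetric. The last condition of Definition \ref{defstab} reads $c-\frac32\le b\le c-\frac12$, so this class is $\stab^s(r)$. Its Euler characteristic is
\[
\chi\big(\mathbb P^2,\cO(bH)\big)+\sum_{j\ge1}\hbar^j\,\chi\big(H,\cO((b+j)H)\big),
\]
which equals \eqref{exind}.

The range $0<c<\frac12$ shows that the factor $\hbar^{k_p}$ cannot be omitted. For a negative slope with $b=-3$, the same Euler characteristic begins with $(1-\hbar)/z_1z_2$, so it is not a monomial multiple of an index vertex. Thus the resolution $X$ does have to change with the slope.

\end{document}
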